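\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}

\title{Chacon's transformation is disjoint from every interval exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Chacon's transformation is disjoint from every interval exchange transformation. Hence a system of complexity $2n+1$ need not be measurably isomorphic to an interval exchange, nor even a factor of one. We also prove that a primitive substitution of constant length which is a measurable factor of an interval exchange has discrete spectrum. This excludes the Thue--Morse and Rudin--Shapiro systems.
\end{abstract}

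\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
La transformation de Chacon est disjointe de tout \'echange d'intervalles. Une substitution primitive de longueur constante qui est facteur mesur\'e d'un \'echange d'intervalles est \`a spectre discret.
\end{abstract}

\section{Introduction}

This work concerns the geometric realization of symbolic systems. We compare two classical sources of sequences with linear complexity: \emph{interval exchanges}, which cut an interval into finitely many pieces and rearrange them by translations, and \emph{substitutions}, which generate words by iterating a replacement rule. The question is whether every system of linear complexity, or at least every primitive substitution, is measurably isomorphic to an interval exchange.

There is no obstruction if countably many intervals are allowed \cite{AOW}. Countable models have also been studied recently for interval translation maps \cite{KTY}. With finitely many intervals, P.~Arnoux and G.~Rauzy \cite{AR} showed that the sequences of complexity $2n+1$ which now bear their names code exchanges of six intervals. In the other direction, A.~Katok \cite{Ka} proved that interval exchanges never mix, and they are in fact disjoint from mixing systems \cite{FL}. J.~Chaika \cite{Ch} proved that a given ergodic system is disjoint from \emph{almost} every interval exchange. With D.~Davis \cite{CD}, he showed that a Baire generic transformation is isomorphic to none.

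These results do not decide the case of the most familiar substitutions. Chacon's transformation, for example, has rank one, is partially rigid, and admits a coding of complexity $2n+1$ \cite{Fe}. It is not \emph{topologically} conjugate to the coding of an interval exchange, because the measures of its cylinders generate a group which is not finitely generated (compare \cite{Pu,BCD}; see \cite{BCE} for recent work on continuous eigenvalues). A measurable isomorphism need not respect that group. We know of no earlier proof that Chacon's transformation, the Thue--Morse system, or any other primitive substitution fails to be measurably an interval exchange.

We answer the question negatively, using an idea of J.-F.~Bertazzon \cite{Be}, developed further in \cite{BB}. To bound the complexity of a toral translation from below, he combines two observations. Averaging along an orbit writes the translation vector as an integer combination of the measures of the pieces. Conservation of mass, as the pieces are refined, leaves few independent measures. We apply both observations to a \emph{limit of induced maps}, in which the errors made by a measurable coding disappear. The contradiction then comes from divisibility, where his came from rational independence.

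\section{Main results and notation}

An \emph{interval exchange} on $k$ letters is a bijection of a half-open interval which is a translation on each of $k$ half-open subintervals forming a partition. We impose no condition on the lengths or on the permutation. Our proofs also apply to minimal \emph{dendric} shifts, whose definition is recalled in Section~\ref{se:sym}. These include the Arnoux--Rauzy shifts.

We call $(Y,T,\nu)$ an \emph{exchange system} if $T$ is an interval exchange or a minimal dendric shift, and $\nu$ is any invariant Borel probability measure. Factors are always measurable factors. Two systems are \emph{disjoint} if the product measure is their only joining.

Define words by
\[
C_0=0,\qquad C_{n+1}=C_n\,C_n\,1\,C_n .
\]
\emph{Chacon's transformation} is the shift $S$ on the set $X$ of two-sided sequences all of whose finite subwords occur in some $C_n$. It has a unique invariant probability measure $\mu$. In Section~\ref{se:p1} we prove the following.

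\begin{theorem}\label{th:1}
Chacon's transformation is disjoint from every exchange system. In particular, it is not a factor of any interval exchange.
\end{theorem}

Together with \cite{Fe}, this gives a minimal subshift of complexity $2n+1$ which shares no nontrivial factor with any interval exchange.

In Section~\ref{se:p2} we turn to substitutions of constant length. Disjointness fails for them in general: the Thue--Morse system has the eigenvalue $-1$, and so does the exchange of two halves of an interval. The statement about factors survives.

\begin{theorem}\label{th:2}
Let $\sigma$ be a primitive substitution of constant length $q\ge2$. If its subshift, with its unique invariant probability measure, is a factor of an exchange system, then it has discrete spectrum.
\end{theorem}

The Thue--Morse and Rudin--Shapiro systems do not have discrete spectrum \cite{Qu}. Hence neither is a factor of an interval exchange.

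\section{Symbolic objects}\label{se:sym}

For a point $y$ of an exchange system, $(y_t)_{t\in\Z}$ denotes its itinerary, and $y_J$ is the word read on an interval of integers $J$. The cylinder of a word $u$ is written $[u]$.

The \emph{extension graph} of a word $w$, possibly empty, in a language is a bipartite graph on two copies of the alphabet. It has an edge from $a$ to $b$ whenever $awb$ is in the language, and isolated vertices are omitted. A subshift is \emph{dendric} if all its extension graphs are trees. We call a shift-invariant probability measure $\lambda$ \emph{acyclic} if the language $\{u:\lambda[u]>0\}$ has no cycle in any of its extension graphs.

The first proposition is the conservation of mass used in \cite{Be}. For dendric shifts it is known \cite{BCD}.

\begin{proposition}\label{pr:mass}
On a fixed finite alphabet, a weak limit of acyclic measures is acyclic. If $\lambda$ is acyclic, then every $\lambda[u]$ belongs to the additive group generated by the measures of the letters.
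\end{proposition}

\begin{proof}
A cycle involves finitely many words. If they have positive measure in the limit, they have positive measure far enough along the sequence. This proves the first assertion.

In the extension graph of $w$, give weight $\lambda[awb]$ to the edge $(a,b)$, and weights $\lambda[aw]$ and $\lambda[wb]$ to its endpoints. The weight of a vertex is the sum of the weights of its edges. So an edge ending at a leaf has the weight of that leaf. Delete this edge, subtract its weight from its other endpoint, and repeat. Since the graph is a forest, every edge is eventually deleted. Thus $\lambda[awb]$ is an integer combination of measures of words of length $|w|+1$. The second assertion follows by induction on the length.
\end{proof}

We also recall how exchange systems behave under induction.

\begin{proposition}\label{pr:ind}
Let $(Y,T,\nu)$ be an ergodic exchange system on $k$ letters, with $\nu$ nonatomic.
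\begin{enumerate}[1)]
\item The cylinders generate the $\sigma$-algebra modulo $\nu$, and there are at most $kN$ words of length $N\ge1$.
\item Let $W=\{y:y_{[-N,N]}=w\}$ have positive measure. There is a partition of $W$ into at most $k+2$ pieces, on each of which the first return time $r$ and the word $y_{[0,r)}$ are constant. Coding the first return map by this partition sends $\nu(\,\cdot\mid W)$ to an acyclic measure.
\end{enumerate}
\end{proposition}

\begin{proof}
A minimal dendric shift on $k$ letters has complexity $(k-1)N+1$, and each of its words has exactly $k$ return words \cite{BD1}. The shift obtained by coding with these return words is again dendric \cite{BD2}. This gives both assertions in the dendric case.

Let $T$ be an interval exchange. Its cylinders are intervals, and at most $(k-1)N+1$ of those of length $N$ are nonempty. The points with a given forward itinerary form an interval $J$. If $J$ has positive length, some $T^nJ$ with $n\ge1$ meets $J$. The itinerary is then periodic and $T^nJ\subset J$, so $T^n$ is the identity on $J$. Periodic points are $\nu$-null, which proves 1).

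The first return map $U$ to the interval $W$ exchanges at most $k+2$ intervals $W_a$, each of which travels uncut until it returns \cite[Chapter 5]{CFS}. Let $w'$ be a word for this induced exchange. The sets $U(W_a)\cap[w']$ and the sets $[w'b]$ form two partitions of the interval $[w']$ into intervals. The edges of the extension graph correspond to their nonempty intersections. List these from left to right. Each edge has an endpoint not used by any earlier edge, so there is no cycle.
\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{se:p1}

We first isolate the obstruction used for both theorems. Fix an integer $q\ge2$ and positive integers $L_n$ with $L_{n+1}/L_n\to q$. Given measurable sets $A_n\subset Y$, put
\[
M_n(y)=\{t\in\Z: T^ty\in A_n\}.
\]
We call $(A_n)$ a \emph{hierarchy of markers} if there are positive integers $s,b,C$ with the following properties.
\begin{enumerate}
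\item[(M1)] For each $R\geq 1$, with probability tending to $1$ as $n\to\infty$, every interval of integers $J\subset[-RL_n,RL_n]$ satisfies
\[
\Big|\,\#(M_n(y)\cap J)-s\,\frac{|J|}{L_n}\Big|\le b .
\]
\item[(M2)] With probability tending to $1$, the set $M_n(y)\cap[0,L_n)$ agrees with a function of the word $y_{[-CL_n,CL_n]}$. The function may depend on $n$.
\end{enumerate}
So markers of level $n$ are evenly spread at scale $L_n$, and they can be read from a window of comparable length.

\begin{proposition}\label{pr:main}
An ergodic exchange system with nonatomic measure has no hierarchy of markers.
\end{proposition}

\begin{proof}
Suppose that it has one. Throughout, $n$ is large.

\medskip\noindent\textbf{Choice of cylinders.}
Fix integers $m\ge0$ and $R\ge1$, and put $R'(m,R)=2q^m(R+C)$. We have $L_n\le L_{n+m}\le2q^mL_n$, so the window $[-RL_n,RL_n]$ is covered by $2R+1$ translates of $[0,L_{n+m})$. By (M1), (M2) and invariance of $\nu$, there are sets $E_n(m,R)$ of measure tending to $0$ such that, for $y\notin E_n(m,R)$:
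\begin{itemize}
\item the inequality of (M1) holds at level $n+m$ for all $J\subset[-RL_n,RL_n]$;
\item the set $M_{n+m}(y)\cap[-RL_n,RL_n]$ is determined by $y_{[-R'L_n,R'L_n]}$, where $R'=R'(m,R)$.
\end{itemize}
The function $\beta_n=\sum_{m,R}2^{-m-R}\mathbf 1_{E_n(m,R)}$ has integral tending to $0$.

Put $R_0=b+1$ and $N_n=R'(0,R_0)L_n$. There are at most $k(2N_n+1)$ cylinders on $[-N_n,N_n]$. Those of measure at least $1/(2k(2N_n+1))$ cover at least half of the space. On one of them, say $W_n$, the mean of $\beta_n$ is at most $2\int\beta_n\,d\nu$. Thus, for a constant $c>0$,
\begin{equation}\label{eq:W}
\nu(W_n)\ge c/L_n,\qquad \nu\big(E_n(m,R)\mid W_n\big)\longrightarrow0\quad\text{for all } m,R.
\end{equation}

Let $U_n$ be the first return map to $W_n$. Call a sequence of events \emph{likely} if their conditional probabilities in $W_n$ tend to $1$. This property is preserved by finite intersections, and by taking preimages under a fixed power of $U_n$.

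\medskip\noindent\textbf{The limit of the induced maps.}
Code $U_n$ on the alphabet $\{1,\dots,k+2\}$ as in Proposition~\ref{pr:ind}. Write $z(y)$ for the itinerary, $\lambda_n$ for its law, and $r_n(a)$ for the return time on the piece $a$ (zero if the piece is empty). After passing to a subsequence,
\[
\lambda_n\to\lambda\ \text{ weakly},\qquad r_n(a)/L_n\to r(a)\in[0,\infty].
\]
By Proposition~\ref{pr:mass}, all the numbers $\lambda[u]$ lie in the finitely generated group
\[
\Gamma=\sum_a\Z\,\lambda[a]\subset\mathbb R .
\]

Call a word $u$ \emph{visible} if $\lambda[u]>0$. Subwords of a visible word are visible. If $u$ is visible, then for large $n$ any given likely event contains a point whose itinerary reads $u$ at prescribed positions.

Kac's formula gives $r_n(a)\lambda_n[a]\nu(W_n)\le1$. By \eqref{eq:W}, $r(a)$ is finite for every visible letter $a$.

\medskip\noindent\textbf{Returns are not too fast.}
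Put $D=s+b$. We claim that
\begin{equation}\label{eq:slow}
r(a_1)+\dots+r(a_D)\ge1\qquad\text{for every visible word } a_1\cdots a_D .
\end{equation}
All points of $W_n\setminus E_n(0,R_0)$ have the same markers of level $n$ in $[0,R_0L_n)$. There is at least one such marker, say $t_*$, because $sR_0-b\ge1$.

It is likely that $y\notin E_n(0,R_0+1)$ and that $U_n^iy\notin E_n(0,R_0)$ for $0\le i\le D$. For such a point, let $0=t_0<t_1<\dots<t_D$ be its successive times of visit to $W_n$. Each $t_*+t_i$ lies in $M_n(y)$. If $t_D<L_n$, the interval $[t_*,t_*+L_n)$ contains $D+1$ markers, whereas (M1) allows at most $s+b=D$. So $t_D\ge L_n$, and \eqref{eq:slow} follows in the limit.

Consequently
\[
H=\sum_{a\ \text{visible}}r(a)\,\lambda[a]\qquad\text{satisfies}\qquad 1/D\le H<\infty .
\]

\medskip\noindent\textbf{Counting markers between two returns.}
Fix $m\ge0$. For $y\in W_n$, let
\[
f_n(y)=\#\big(M_{n+m}(y)\cap[0,r_n(z_0(y)))\big).
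\]
Choose an integer $R$ larger than $r(a)$ for all visible letters $a$. Put $R'=R'(m,R)$ and $p=D(R'+1)$.

Suppose that $z_{[-p,p]}(y)$ is visible. By \eqref{eq:slow}, the $p$ returns before time $0$ last longer than $R'L_n$, and so do the $p$ returns after it. The word $z_{[-p,p]}(y)$ therefore determines $y_{[-R'L_n,R'L_n]}$. Also $r_n(z_0(y))\le RL_n$. Hence there is an integer-valued function $g_n$ on the visible words of length $2p+1$ such that
\[
f_n(y)=g_n\big(z_{[-p,p]}(y)\big)
\]
whenever $y\notin E_n(m,R)$ and this word is visible. By (M1), $0\le g_n\le sR+b$. Along a further subsequence, $g_n$ is a fixed function $g$. This extraction changes neither $\lambda$ nor $r$.

Let $\ell\ge1$, and let $z_{[-p,\ell-1+p]}$ be a visible word. For large $n$ it is read by a point $y\notin E_n(m,\ell R)$ such that $U_n^iy\notin E_n(m,R)$ for $0\le i<\ell$. The sum $\sum_{i<\ell}f_n(U_n^iy)$ counts the markers of level $n+m$ in an interval of length $\sum_{i<\ell}r_n(z_i)$. Apply (M1) and let $n\to\infty$. Since $L_n/L_{n+m}\to q^{-m}$, we obtain
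\[
\Big|\sum_{i=0}^{\ell-1}g\big(z_{[i-p,i+p]}\big)-\frac{s}{q^m}\sum_{i=0}^{\ell-1}r(z_i)\Big|\le b .
\]
This holds for $\lambda$-almost every $z$. Integrate, divide by $\ell$, and let $\ell\to\infty$:
\[
\frac{sH}{q^m}=\sum_{u}g(u)\,\lambda[u]\ \in\ \Gamma ,
\]
where $u$ runs over the visible words of length $2p+1$.

Neither $H$ nor $\Gamma$ depends on $m$. So the nonzero element $sH$ of $\Gamma$ is divisible in $\Gamma$ by every power of $q$. This is impossible, since $\Gamma$ is a free abelian group of finite rank.
\end{proof}

We now construct markers from Chacon's words. In the rest of this section $q=3$ and
\[
L_n=|C_n|=(3^{n+1}-1)/2 .
\]
For $x\in X$, let $P_n(x)$ be the set of positions at which an occurrence of $C_n$ starts. The next lemma is a counting form of the classical shift by one caused by the spacer, which underlies \cite{JRS}.

\begin{lemma}\label{le:chacon}
Let $x,x'\in X$.
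\begin{enumerate}[1)]
\item Consecutive elements of $P_n(x)$ differ by $L_n$ or $L_n+1$. In the second case the two occurrences are separated by the letter $1$.
\item Let $1\le j\le n$ and $t\in P_n(x)\setminus P_n(x')$. Then $Q=P_j(x)\cap[t,t+L_n)$ has $3^{n-j}$ elements, and
\[
\#\big(Q\cap P_j(x')\big)\le2\,\#\{u\in Q:\ u-1\in P_j(x')\text{ or }u+1\in P_j(x')\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $N\ge n$, the recursion writes $C_N$ as a succession of \emph{standard} copies of $C_n$, separated by at most one letter $1$. We show by induction on $n$ that every occurrence of $C_n$ is standard. This is clear for $n=0$. The numbers of letters separating successive standard copies of $C_n$ follow the pattern $0,1,*,0,1,*,\dots$. The pair $(0,1)$ therefore appears only inside a standard copy of $C_{n+1}$. An occurrence of $C_{n+1}$ displays this pair, so it is standard. This proves 1) and gives the cardinality of $Q$.

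We prove the inequality by induction on $n\ge j$. For $n=j$, its left side is zero. For $n>j$, consider the three copies of $C_{n-1}$ in $x$ which start at
\[
t,\qquad t+L_{n-1},\qquad t+2L_{n-1}+1 .
\]
Call a copy \emph{aligned} if its starting point lies in $P_{n-1}(x')$. They are not all aligned, since otherwise 1) would give $t\in P_n(x')$. If none is aligned, add the three inequalities of level $n-1$.

Otherwise, some copy which is not aligned is adjacent to an aligned one. By 1), its starting point is at distance exactly $1$ from $P_{n-1}(x')$. Each of its $3^{n-1-j}$ points of $Q$ is then at distance $1$ from $P_j(x')$. None of these points belongs to $P_j(x')$, because $L_j\ge4$. The left side is thus at most $2\cdot3^{n-1-j}$, and the right side is at least this number.
\end{proof}

We use two published results. Chacon's transformation is weakly mixing and has minimal self-joinings of all orders \cite{JRS}. If a system $(X,S,\mu)$ with these properties is not disjoint from an ergodic system $Y$, then for some $s\ge1$ the symmetric power $(X^s,S^{\times s},\mu^{\otimes s})/\mathfrak S_s$ is a factor of $Y$ \cite{JR}. Here $\mathfrak S_s$ permutes the coordinates.

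\begin{proof}[Proof of Theorem \ref{th:1}]
By ergodic decomposition of joinings, it suffices to treat ergodic $\nu$. Suppose that $(Y,T,\nu)$ is not disjoint from Chacon's transformation. Then almost every $y$ determines, equivariantly, an unordered family $\{x^1,\dots,x^s\}$ distributed as $s$ independent points of $X$. In particular, $\nu$ is nonatomic. Let $A_n$ be the event that $0\in P_n(x^i)$ for some $i$, so that
\[
M_n(y)=P_n(x^1)\cup\dots\cup P_n(x^s).
\]
We check (M1) and (M2), which contradicts Proposition~\ref{pr:main}. We shall use that $\mu\{x:0\in P_n(x)\}\le1/L_n$.

\medskip\noindent\textbf{The markers are evenly spread.}
Fix $R$. The probability that two of the sets $P_n(x^i)$ meet inside $[-RL_n,RL_n]$ is at most $s^2(2RL_n+1)/L_n^2$, which tends to $0$. For large $n$ and $J$ in this window, Lemma~\ref{le:chacon} shows that $\#(P_n(x^i)\cap J)$ is within $2$ of $|J|/L_n$. So (M1) holds with $b=2s$.

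\medskip\noindent\textbf{The markers can be read locally.}
Fix $j\ge1$. Choose $\rho$ and a set $A'$, depending only on $y_{[-\rho,\rho]}$, such that $\nu(A_j\triangle A')\le9^{-j}$. Put
\[
F=(A_j\triangle A')\cup(A_j\cap T^{-1}A_j).
\]
Two markers at adjacent positions must come from different points $x^i$. Independence and $L_j\ge3^j$ therefore give $\nu(F)\le2s^29^{-j}$.

Take $n\ge j$ with $L_n>\rho$, and put $\theta=3^{n-j}/(6s)$. Call $y$ \emph{good} if $T^uy\in F$ for fewer than $\theta$ times $u\in[-1,2L_n]$. This interval has at most $4\cdot3^n$ elements. By Markov's inequality,
\begin{equation}\label{eq:good}
\nu\{y\text{ is not good}\}\le48s^33^{-j}.
\end{equation}

Let $y$ and $y'$ be good and have the same letters on $[-3L_n,3L_n]$. We claim that they have the same markers of level $n$ in $[0,L_n)$.

Let $Z$ be the set of $u\in[-1,2L_n]$ with $T^uy\in F$ or $T^uy'\in F$. Then $\#Z<2\theta$, and $M_j(y)$ and $M_j(y')$ agree on $[-1,2L_n]\setminus Z$. Suppose that some $t\in[0,L_n)$ lies in $M_n(y)\setminus M_n(y')$, say $t\in P_n(x^1)$. Put
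\[
Q=P_j(x^1)\cap[t,t+L_n),\qquad Q'=\{u\in Q:\ u-1\in M_j(y')\text{ or }u+1\in M_j(y')\}.
\]
Apply Lemma~\ref{le:chacon} to $x^1$ and to each of the $s$ points determined by $y'$. This gives
\[
\#Q-\#Z\le\#\big(Q\cap M_j(y')\big)\le2s\,\#Q'.
\]
Let $u\in Q'$, and let $v\in\{u-1,u+1\}$ lie in $M_j(y')$. Either $v\in Z$, or both $u$ and $v$ lie in $M_j(y)$, in which case $\min(u,v)\in Z$. So every point of $Q'$ is within distance $1$ of $Z$. The points of $Q$ are at least $4$ apart, hence $\#Q'\le\#Z$. We conclude that
\[
3^{n-j}=\#Q\le(2s+1)\,\#Z<6s\theta=3^{n-j},
\]
a contradiction. Exchanging $y$ and $y'$ completes the proof of the claim.

Thus, for all large $n$, the set $M_n(y)\cap[0,L_n)$ is a function of $y_{[-3L_n,3L_n]}$ outside the set in \eqref{eq:good}. Since $j$ is arbitrary, (M2) holds with $C=3$.
\end{proof}

\section{Proof of Theorem \ref{th:2}}\label{se:p2}

Let $X_\sigma$ be the two-sided subshift of $\sigma$, and let $d_H$ denote Hamming distance. We first identify the letters whose iterates nearly coincide, in the spirit of Dekking's coincidence condition \cite{De}. For letters $a,a'$, the sequence $q^{-n}d_H(\sigma^n(a),\sigma^n(a'))$ is nonincreasing. Its limit $d(a,a')$ is a pseudometric bounded by $1$, and for every $n$,
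\begin{equation}\label{eq:d}
d(a,a')=q^{-n}\sum_{i<q^n}d\big(\sigma^n(a)_i,\sigma^n(a')_i\big).
\end{equation}
Write $a\sim a'$ when $d(a,a')=0$. By \eqref{eq:d}, $\sigma$ induces a primitive substitution $\tau$ of length $q$ on the equivalence classes. Replacing each letter by its class maps $X_\sigma$ onto $X_\tau$. The next two propositions treat the two possible cases.

\begin{proposition}\label{pr:fin}
If $X_\tau$ is finite, then $X_\sigma$ has discrete spectrum.
\end{proposition}

\begin{proposition}\label{pr:inf}
Suppose that $X_\tau$ is infinite, and put $B_n=\tau^n(X_\tau)$. There are $\delta>0$ and an integer $K$ such that, for all $n$, all $x\in B_n$ and all $x'\in X_\tau\setminus B_n$,
\[
d_H\big(x_{[0,Kq^n)},x'_{[0,Kq^n)}\big)\ge\delta q^n .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{pr:fin}]
Let $P$ be a common period of the points of $X_\tau$, and put
\[
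\eta_n=\max_{a\sim a'}q^{-n}d_H\big(\sigma^n(a),\sigma^n(a')\big),
\]
which tends to $0$. Every $x\in X_\sigma$ is a shift of some $\sigma^n(z)$ with $z\in X_\sigma$, and $z_i\sim z_{i+jP}$ for all $i,j$. So $x$ and $S^{jPq^n}x$ differ on a set of upper density at most $\eta_n$.

Let $f$ be the indicator of a letter. The ergodic theorem gives $\|f\circ S^{jPq^n}-f\|_2^2\le\eta_n$ for all $j\in\Z$. The orbit of $f$ is therefore covered by $Pq^n$ closed balls of radius $\sqrt{\eta_n}$, so it is precompact in $L^2$. These functions and their shifts generate the $\sigma$-algebra. Hence the spectrum is discrete.
\end{proof}

We need the recognizability of primitive substitutions with infinite subshift \cite{Mo,Qu}. For $\tau$, it says that the sets $S^iB_n$, $0\le i<q^n$, form a partition of $X_\tau$ into clopen sets, cyclically permuted by $S$.

\begin{proof}[Proof of Proposition \ref{pr:inf}]
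Let $\delta$ be the smallest positive value of $d$. By \eqref{eq:d}, the images of two distinct classes under $\tau^j$ differ in at least $\delta q^j$ positions. Choose $e$ such that membership in $B_1$ depends only on the letters in $[-e,e]$, and put $K=2e+q$.

The sets $B_j$ decrease from $B_0=X_\tau$. Let $j<n$ be the largest index with $x'\in B_j$. We can write $x=\tau^j(z)$ and $x'=\tau^j(z')$, with $z\in B_1$ and $z'\in X_\tau\setminus B_1$. Since $S^qB_1=B_1$, the sequences $z$ and $z'$ differ on each interval $[qi-e,qi+e]$. They therefore differ on every interval of length $K$, and so at $q^{n-j}$ or more positions of $[0,Kq^{n-j})$. Each such position produces at least $\delta q^j$ differences between $x$ and $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Suppose that $X_\sigma$ is a factor of an exchange system $(Y,T,\nu)$ and does not have discrete spectrum. Passing to an ergodic component, we may assume that $\nu$ is ergodic. By Proposition~\ref{pr:fin}, $X_\tau$ is infinite. We obtain a factor map $\varphi:Y\to X_\tau$, and $\nu$ is nonatomic.

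Put $L_n=q^n$ and $A_n=\varphi^{-1}(B_n)$. Each $M_n(y)$ is a coset of $q^n\Z$, so (M1) holds with $s=b=1$.

Let $\eta>0$. Choose a function $\psi$ of some window $y_{[-\rho,\rho]}$ which agrees with the letter $\varphi(y)_0$ outside a set of measure $\eta$. Take $n$ with $q^n\ge\rho$. Call $y$ good if $\psi(T^ty)\ne\varphi(y)_t$ for fewer than $\delta q^n/2$ times $t\in[0,(K+1)q^n)$. The points which are not good have measure at most $2(K+1)\eta/\delta$.

Let $y,y'$ be good and have the same letters on $[-(K+2)q^n,(K+2)q^n]$. Then $\varphi(y)$ and $\varphi(y')$ differ at fewer than $\delta q^n$ positions of $[0,(K+1)q^n)$. By Proposition~\ref{pr:inf}, no $t\in[0,q^n)$ can belong to just one of $M_n(y)$ and $M_n(y')$. Since $\eta$ is arbitrary, (M2) holds with $C=K+2$. This contradicts Proposition~\ref{pr:main}.
\end{proof}

\begin{remark}
Let us indicate the limits of the argument. The eigenvalues $e^{2i\pi/q^n}$ alone provide markers satisfying (M1). The absence of discrete spectrum is used only to read these markers from a window of length $O(q^n)$. Our proof therefore says nothing about substitutions with discrete spectrum. It also uses the infinite divisibility by $q$. Some arithmetic restriction of this kind is necessary, because self-similar interval exchanges are themselves coded by primitive substitutions, whose dominant eigenvalues are algebraic units. We do not obtain a classification of all substitutions that are interval exchanges.
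\end{remark}

\end{document}
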